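\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\GW}{\mathbf{GW}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\SK}{\mathrm{SK}_1}
\newcommand{\KS}{\mathrm{K}_1\mathrm{Spin}}
\newcommand{\hC}{{hC_2}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Br}{Br}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}

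\begin{document}
\title[Unitary $SK_1$ and Kneser--Tits in dimension three]
{Unitary $SK_1$ and the Kneser--Tits problem in cohomological dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a field of characteristic not $2$ and of cohomological $2$-dimension at most $3$. We prove that the unitary and spinor Whitehead groups of division algebras of exponent $2$ and arbitrary index are trivial over $F$. In characteristic $0$ we then prove the Kneser--Tits conjecture over $F$ for all groups not of type $A$, with the possible exception of one Tits index of type $E_8$.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be an isotropic, simply connected, absolutely almost simple group over an infinite field $F$. Its Whitehead group is $W(F,G)=G(F)/G(F)^+$, where $G(F)^+$ is generated by the rational points of the unipotent radicals of the parabolic $F$-subgroups. The Kneser--Tits problem asks when this group is trivial.

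For $G$ of classical type, $W(F,G)$ is either trivial or one of the three groups
$$
\SK(D)=\frac{\{a\mid \Nrd(a)=1\}}{[D^*,D^*]},\qquad
\SK(D,\tau)=\frac{\{a\mid \Nrd(a)\in F^*\}}{\Sigma_\tau(D)},
$$
$$
\KS(D)=\frac{\{a\mid \Nrd(a)\in F^{*2}\}}{\Sigma_\tau(D)\,[D^*,D^*]};
$$
see \cite{G2} and \cite{MY}. Here $D$ is a finite-dimensional division algebra, $a$ ranges over $D^*$, and $\Sigma_\tau(D)$ is the group generated by the units fixed by an involution $\tau$. In the second group $\tau$ is unitary, so the center $K$ of $D$ is quadratic over the fixed field $F$, and $[D^*,D^*]\subseteq\Sigma_\tau(D)$. In the third group, which occurs in type $D_n$, the center is $F$ and $\tau$ is symplectic. We will prove the following two theorems.

\begin{theorem}\label{th:unitary}
Let $F$ be a field of characteristic not $2$ with $\cd_2F\le 3$.
\begin{enumerate}
\item[(a)] If $D$ is a division algebra of exponent $2$ with a unitary $K/F$-involution $\tau$, then $\SK(D,\tau)=1$.
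\item[(b)] If $D$ is a central division $F$-algebra with a symplectic involution, then $\KS(D)=1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:KT}
Let $F$ be a field of characteristic $0$ with $\cd_2F\le3$, and let $G$ be an isotropic, simply connected, absolutely almost simple $F$-group. If $G$ is not of type $A$ and its Tits index is not $E_{8,1}^{133}$, then $W(F,G)=1$.
\end{theorem}

Nontrivial Whitehead groups have mostly been found by means of valuations and gradings, following Platonov and Yanchevski\u\i. Hazrat and Wadsworth \cite{HW} computed the unitary $\SK$ of many graded division algebras, and Wadsworth and Yanchevski\u\i\ \cite{WY} showed that it does not change on passing to the quotient division ring. Their examples begin in cohomological dimension $4$, where Th.~\ref{th:unitary}(a) is already false (see Ex.~\ref{ex:sharp}).

In dimension at most $2$ all Whitehead groups vanish. This is due to Yanchevski\u\i\ in type $A$, to Gille \cite{G2} in all but one of the other cases over perfect fields, and to \v Cesnavi\v cius \cite{Ce}, who recently settled the index $E_{7,1}^{66}$. In dimension $3$, Suslin \cite{S2} conjectured that $\SK(D)=1$, and the same is expected of $\SK(D,\tau)$. For algebras of degree $4$ this follows from theorems of Rost (see \cite[\S17]{KMRT}) and Merkurjev \cite{M2}. Over function fields of $p$-adic curves, Bhaskhar \cite{Bh} treated $\SK(D)$ for odd prime exponent different from $p$, given enough roots of unity, and Pei \cite{Pe} proved Th.~\ref{th:unitary}(a) for $p\neq2$. Over those fields an algebra of exponent $2$ has index at most $4$. Over general fields of dimension $3$ its index can be any power of $2$.

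Th.~\ref{th:unitary} is deduced from the following descent theorem for the whole $K$-theory of $D$. The deduction uses all the higher $K$-groups, and not only the vanishing of $\SK(D)$.

\begin{theorem}\label{th:K}
Let $F$ be as in Th.~\ref{th:unitary}, and let $D$ be a central division $F$-algebra of exponent $2$. After localization at $2$, the map $K_j(D)\to K_j^{\et}(D)$ is bijective for $j\ge2$ and injective for $j=1$. Moreover, $\SK(D)=1$, and $\Nrd\colon K_2(D)\to K_2(F)$ is an isomorphism.
\end{theorem}

The proof uses the weight filtration of Kahn and Levine \cite{KL} on the $K$-theory spectrum of $D$. In \S2 we show that its layers of weight at least $2$ are the same as for $F$. Any failure of descent in positive degree therefore lies in weight $1$, where an involution of the first kind acts by $-1$. Such a failure would produce a nonzero class in degree $-1$ of the homotopy fixed points of the involution. In \S3 we identify that group with an odd Witt group of $D$, which is zero. Ths.~\ref{th:K} and~\ref{th:unitary} are proved in \S4, and Th.~\ref{th:KT} in \S5.

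Because the method needs an involution of the first kind, it does not prove Suslin's conjecture for other exponents. We also leave the index $E_{8,1}^{133}$ open.

\section{The coniveau tower of a division algebra}

In this section $k$ is an infinite perfect field of characteristic not $2$ with $\cd_2k\le3$, and $D$ is a central simple $k$-algebra of exponent at most $2$. All groups, complexes, motives and spectra are localized at $2$.

For a smooth quasi-projective $k$-variety $Y$, let $z^q(Y)$ be Bloch's complex of codimension $q$ cycles on $Y\times\Delta^\bullet$. Let $z^q_D(Y)$ be the subcomplex of cycles in which each subvariety $W$ has multiplicity divisible by $\ind(D_{k(W)})$. For a finite extension $E/k$, set
$$
f_q(E)=\Big|\,n\mapsto \varinjlim_W \bK^W(\Delta^n_E;D)\,\Big|,\qquad s_q(E)=f_q(E)/f_{q+1}(E).
$$
Here $W$ ranges over the closed subsets meeting every face in codimension at least $q$, and $\bK^W$ is the $K$-theory spectrum of perfect complexes of $D\otimes\OO$-modules supported on $W$. We have $f_0(E)\simeq\bK(D_E)$ by homotopy invariance, and $\pi_jf_q(E)=0$ for $j<q$. We use the following results of \cite{KL}.
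\begin{enumerate}
\item[(K1)] The cycle map $s_q(E)\to z^q_D(E)$ is an equivalence. In each simplicial degree this map is given by passing to $\pi_0$ and then to the generic points of the supports. The induced maps to $K_1(E)$ and $K_2(E)$, for $q=1,2$, are compatible with the reduced norms.
\item[(K2)] The groups $\Z/\ind(D_E)\Z$ are the values on fields of a birational sheaf with transfers $N$. Viewing $N$ in Voevodsky's category $\mathrm{DM}^{\rm eff}(k)$, we have
$$H^{2q-n}(Y,N(q))\cong H_n\big(z^q(Y)/z^q_D(Y)\big).$$
\end{enumerate}
By (K1), $s_0(E)$ is the discrete group $K_0(D_E)$. Hence $f_1(E)$ is the $0$-connected cover of $\bK(D_E)$, and $\pi_1s_1(E)=K_1(D_E)$.

We also use Voevodsky's theorem \cite{V} in its Beilinson--Lichtenbaum form. It says that the cone of the map from $\Z(n)$ to its \'etale version has Zariski cohomology sheaves $\mathcal H^{i-1}(\Q/\Z(n))$ in degrees $i\ge n+2$, and no others.

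Let $C$ be a smooth conic over $k$, and let $M'_C$ be the cone of the fundamental class $\Z(1)[2]\to M(C)$. The structure map $M(C)\to\Z$ factors through $M'_C$. Let $T_C$ be the cone of $M_C'\to\Z$. It vanishes over any field over which $C$ has a point.

\begin{lemma}\label{lem:conic}
For all $M\in\mathrm{DM}^{\rm eff}(k)$ and $q\ge2$, we have $H^*(k,M\otimes T_C(q))=0$.
\end{lemma}

\begin{proof}
The motives $M$ with this property form a localizing subcategory. By \cite{Bo} we may thus take $M=M(V)$, with $V$ smooth and projective of dimension $v$. By duality the groups in question are the groups $H^*(V,T_C(q+v))$. In the coniveau spectral sequence, a point of $V$ of dimension $i$ with residue field $E$ contributes $H^*(E,T_C(q+i))$, and $\cd_2E\le 3+i$. It therefore suffices to prove
\begin{equation}\label{eq:field}
H^*(E,T_C(n))=0\qquad\text{if }n\ge2\text{ and }\cd_2E\le n+1 .
\end{equation}
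The \'etale cohomology of $T_C(n)$ is zero. For a motive $P$, let $\Delta(P)$ be the cone of $R\Gamma(E,P)\to R\Gamma_{\et}(E,P)$. We must show that $\Delta(T_C(n))=0$.

The bound on $\cd_2E$ gives $\Delta(\Z(n+1))=0$. It also shows that $\Delta(\Z(n))$ is the single group $H^{n+2}_{\et}(E,\Z(n))$, placed in degree $n+2$. Furthermore,
$$
\Delta(M(C)(n))=R\Gamma_{\rm Zar}\big(C_E,\mathcal H^{n+2}(\Q/\Z(n+1))\big)[-n-1].
$$
We claim that this sheaf has no nonzero global section. As $C_E$ is a curve, every section comes from $H^{n+2}_{\et}(C_E,\Q/\Z(n+1))$. By the Leray spectral sequence, push-forward identifies that group with $H^n(E,\Q/\Z(n))=K_n^M(E)\otimes\Q/\Z$, which is divisible. The classes supported at a closed point of degree at most $2$ include all multiples of $2$, hence all classes. So every class vanishes at the generic point, which proves the claim.

It follows that $\Delta(M(C)(n))$ is the single group $H^{n+2}_{\et}(E,M(C)(n))$ in degree $n+2$. This group maps isomorphically to $H^{n+2}_{\et}(E,\Z(n))$, since $T_C(n)$ has no \'etale cohomology and $H^j_{\et}(E,\Z(n+1))=0$ for $j\ge n+3$. This proves \eqref{eq:field}.
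\end{proof}

We now split $D$ one symbol at a time, as in Suslin's treatment of reduced norms in dimension $2$ \cite{S1}.

\begin{proposition}\label{prop:high}
For $q\ge2$ the inclusion $z^q_D(k)\to z^q(k)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
By Merkurjev's theorem, $D$ is Brauer equivalent to a product of quaternion algebras. Let $C_1,\dots,C_r$ be their conics, and put $Y_i=C_1\times\dots\times C_i$ and $M_i=N\otimes M(Y_i)$. By duality and (K2),
$$
H^j(k,M_i(q))=H_{2q-j}\big(z^{q+i}(Y_i)/z_D^{q+i}(Y_i)\big).
$$
This group is zero for $j>q$ for reasons of dimension. It is zero for all $j$ when $i=r$, because $D$ splits over every field over $Y_r$.

Suppose that $H^*(k,M_{i+1}(q))=0$ for all $q\ge2$, and let $C=C_{i+1}$. By Lemma~\ref{lem:conic} and the definition of $M'_C$, for $q\ge2$ we have
$$
H^j(k,M_i(q))\cong H^j(k,M_i\otimes M'_C(q))\cong H^{j+3}(k,M_i(q+1)).
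$$
Iterating, we get $H^j(k,M_i(q))\cong H^{j+3m}(k,M_i(q+m))$, which is zero for large $m$. By descending induction on $i$, $H^*(k,N(q))=0$ for $q\ge2$.
\end{proof}

For a presheaf of spectra $P$ on finite extensions of $k$, let $\HH(P)$ be its \'etale hypercohomology spectrum over $k$. There is a strongly convergent spectral sequence $H^i(k,\pi_jP(\bar k))\Rightarrow\pi_{j-i}\HH(P)$, whose terms vanish for $i>4$. Let $\varphi(P)$ be the fiber of $P(k)\to\HH(P)$. In Th.~\ref{th:K}, $K^{\et}_j(D)$ means $\pi_j\HH(f_0)$.

\begin{corollary}\label{cor:phi}
\begin{enumerate}
\item[(a)] The map $\pi_j\varphi(f_1)\to\pi_j\varphi(s_1)$ is bijective for $j\ge1$.
\item[(b)] We have $\pi_1\varphi(s_1)=\SK(D)$, and $\pi_j\varphi(s_1)=\pi_js_1(k)$ for $j\ge2$. These groups are killed by $\ind(D)$.
\item[(c)] The map $\pi_1\HH(f_1)\to\pi_1\HH(s_1)=k^*$ is injective.
\end{enumerate}
\end{corollary}

\begin{proof}
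Prop.~\ref{prop:high} applies to all finite extensions of $k$, so $s_q\simeq\Z(q)[2q]$ for $q\ge2$. Hence $\varphi(s_q)=0$ for $q\ge3$, and the only homotopy group of $\varphi(s_2)$ is $H^4_{\et}(k,\Z(2))$, in degree $-1$. The connectivity of $f_q(k)$ and of $\HH(f_q)$ tends to infinity with $q$. Thus $\varphi(f_3)=0$ and $\pi_j\varphi(f_2)=0$ for $j\ge0$, which gives (a). Likewise (c) holds because $\pi_1\HH(s_q)=H^{2q-1}_{\et}(k,\Z(q))=0$ for $q\ge2$.

For (b), note that $s_1(\bar k)=\bar k^*[1]$. So $\pi_1\HH(s_1)=k^*$ and $\pi_j\HH(s_1)=0$ for $j\ge2$. Since $z^1(k)\simeq k^*[1]$, the groups in (b) are homology groups of $z^1(k)/z^1_D(k)$.
\end{proof}

\section{Involutions and homotopy fixed points}

We recall some facts from \cite{Sch}. A pretriangulated dg category with duality, with $2$ invertible, has Grothendieck--Witt spectra $\GW^{[n]}$, one for each shift of the duality. The $n$th shifted duality gives an action of the group $C_2$ of order $2$ on the connective $K$-theory spectrum; with this action we call it $\bK^{[n]}$. The forgetful map factors through a map
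\begin{equation}\label{eq:hl}
\GW^{[n]}\longrightarrow(\bK^{[n]})^\hC .
\end{equation}
There is a fiber sequence
\begin{equation}\label{eq:bott}
\GW^{[n]}\longrightarrow\bK\overset{H}\longrightarrow\GW^{[n+1]},
\end{equation}
where $H$ is the hyperbolic map. A duality-stable thick subcategory and its quotient give a fiber sequence of Grothendieck--Witt spectra. The negative homotopy groups of $\GW^{[n]}$ are the triangular Witt groups. For a division algebra with involution the odd Witt groups vanish \cite{Ra}, so
\begin{equation}\label{eq:odd}
\pi_{-1}\GW^{[0]}(D,\tau)=0.
\end{equation}

Call a category with duality \emph{complete} if \eqref{eq:hl} is an equivalence for all $n$. Let $F$ be a field of characteristic not $2$ with $\cd_2F<\infty$. By the theorem of Berrick, Karoubi, Schlichting and \O stv\ae r \cite[Th.~2.4]{BKSO}, $\Perf(X)$ is complete for every projective $F$-variety $X$ and every duality with values in a line bundle. We transfer this to division algebras through quadrics. The relation between the Witt groups of quadrics and of Clifford algebras that underlies the proof was studied by Xie \cite{X}.

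\begin{proposition}\label{prop:hl}
Let $D$ be a division algebra of exponent $2$ with center $K$, and let $\tau$ be an involution of either kind on $D$. If $F=K^\tau$ has characteristic not $2$ and $\cd_2F<\infty$, then $(\Perf(D),\tau)$ is complete.
\end{proposition}

\begin{proof}
If $\tau$ is unitary, then $[D]$ has trivial corestriction, so it comes from $H^2(F,\Z/2)$. Thus in both cases Merkurjev's theorem gives a form $q_0\in I^2F$ whose Clifford invariant becomes $[D]$ over $K$.

If $K=F$, let $q=q_0\perp\langle1\rangle$. If $K=F(\sqrt c)$, let $q$ be the sum of $q_0\perp\langle1,-c\rangle$ and a hyperbolic form, chosen so that $4$ divides $\dim q$. The even Clifford algebra $C_0(q)$ has center $K$ and is Brauer equivalent to $D$. Let $X$ be the quadric of $q$. We choose a duality on $\Perf(X)$ and a duality-stable subcategory $\mathcal A$ as follows:
\begin{align*}
\dim X&=2m+1: & \mathcal A&=\langle\OO(-m),\dots,\OO(m)\rangle, &&\text{duality with values in }\OO;\\
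\dim X&=2m: & \mathcal A&=\langle\OO(1-m),\dots,\OO(m)\rangle, &&\text{duality with values in }\OO(1).
\end{align*}
The subcategory $\mathcal A$ is admissible, and $\Perf(X)/\mathcal A\simeq\Perf(C_0(q))\simeq\Perf(D)$; see \cite{ABB}.

For an admissible duality-stable subcategory, both sides of \eqref{eq:hl} give fiber sequences. So completeness satisfies two-out-of-three. A category with a semiorthogonal decomposition into two pieces exchanged by the duality is complete, since by additivity both sides of \eqref{eq:hl} are the $K$-theory of one piece. This applies to $\mathcal A$ in the second case, and to $\mathcal A/\langle\OO\rangle$ in the first, where $\langle\OO\rangle=\Perf(F)$ is complete. Hence $\Perf(D)$ is complete for the duality $\vee$ induced from $X$.

It remains to identify $\vee$. The indecomposable objects of $\Perf(D)$ are the shifts of the simple module $S$. After shifting the duality we may therefore assume that $S^\vee\cong S$. The duality is then the one defined by the $F$-linear adjoint involution of the hyperbolic form on the generator $S\oplus S^\vee$, whose derived endomorphism algebra is $M_2(D)$ in degree $0$.

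When $K\ne F$, this involution is unitary. Indeed, over a separable closure of $F$ the two factors of $\Perf(X)/\mathcal A$ are generated by $S'(1)$ and $S''(1)$, where $S'$ and $S''$ are the spinor bundles. As $\dim X\equiv2\pmod 4$, we have $S'^*\cong S''(1)$ \cite[Th.~2.8]{Ot}. So the duality exchanges the two factors.

By hermitian Morita theory, $\vee$ agrees up to sign with the duality defined by $\tau$. A change of sign amounts to a shift by $2$, and completeness does not depend on the shift.
\end{proof}

For a connective spectrum with $C_2$-action, homotopy fixed points commute with localization at $2$. This is because homotopy orbits do, while the Tate construction is $2$-local and is not changed by the localization. So Prop.~\ref{prop:hl} also holds for the localized spectra.

\begin{lemma}\label{lem:wall}
In Prop.~\ref{prop:hl}, let $\tau$ be unitary or symplectic. Let $a\in D^*$ satisfy $\tau(a)\equiv a$ modulo $[D^*,D^*]$. If the class of $a$ in $K_1(D)_{(2)}$ lifts to $\pi_1\big(\bK^{[1]}(D)_{(2)}\big)^\hC$, then $a\in\Sigma_\tau(D)[D^*,D^*]$.
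\end{lemma}

\begin{proof}
By Prop.~\ref{prop:hl} and \eqref{eq:bott}, we have $H(a^m)=0$ in $\pi_1\GW^{[2]}(D,\tau)$ for some odd $m$. This group is the abelianized stable isometry group of skew-hermitian forms over $(D,\tau)$. The element $H(a)$ is, up to sign, the class of the isometry $\mathrm{diag}(a,\tau(a)^{-1})$ of a hyperbolic plane. Wall's spinor norm \cite{Wa} is a homomorphism from the stable isometry group to $D^*/\Sigma_\tau(D)[D^*,D^*]$, and it takes this isometry to $a$. So $a^m$ is trivial in this quotient. So is $a^2\equiv a\tau(a)$, and hence so is $a$.
\end{proof}

Now let $K$ be perfect, and form the tower of \S2 over $k=K$. The duality defined by $\tau$ acts on the categories used to define $f_q$. In the unitary case we restrict to supports stable under the conjugation $\iota=\tau|_K$, which are cofinal. So the tower is a tower of spectra with $C_2$-action.

At a regular point of codimension $q$, the dual of a module of finite length is a module of the same length placed in degree $q$. Since the cycle map factors through $\pi_0$ in each simplicial degree, we obtain the following.
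\begin{equation}\label{eq:action}
\text{\parbox{0.8\textwidth}{For the $n$th shifted duality, the equivalence $s_q\simeq z^q_D$ is equivariant when the generator of $C_2$ acts on the complex $z^q_D$ by $(-1)^{q+n}\iota$.}}
\end{equation}

\section{Proofs of the theorems on division algebras}

We may assume in both proofs that $F$ is perfect. Indeed, for a finite purely inseparable extension, both composites of restriction and transfer in $K$-theory are multiplication by the degree, which is odd. Passing to the perfect closure therefore does not change $\bK(D)_{(2)}$, its $C_2$-action, or the Galois group. The field $F$ is infinite since $D$ is noncommutative. As in \S2, everything is localized at $2$.

\begin{proposition}\label{prop:one}
Let $k$ and $D$ be as in \S2, with $D$ a division algebra of exponent $2$. Then $\pi_j\varphi(f_1)=0$ for $j\ge1$. Equivalently, $\SK(D)=1$ and $s_1(k)\simeq K_1(D)[1]$.
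\end{proposition}

\begin{proof}
Choose an involution of the first kind on $D$, and use the unshifted duality. Consider the exact sequence
$$
\pi_0\,f_0(k)^\hC\longrightarrow\pi_0\,s_0(k)^\hC\longrightarrow\pi_{-1}\,f_1(k)^\hC\longrightarrow\pi_{-1}\,f_0(k)^\hC .
$$
The last group is zero by Prop.~\ref{prop:hl} and \eqref{eq:odd}. The second group is $K_0(D)$, and the hermitian form $\langle1\rangle$ maps to its generator. Hence
\begin{equation}\label{eq:vanish}
\pi_{-1}\,f_1(k)^\hC=0 .
\end{equation}

Fix $j\ge1$, and put $B=\pi_j\varphi(s_1)$ and $B'=\pi_js_1(k)$. By Cor.~\ref{cor:phi}(b), $B$ is a $2$-group of finite exponent contained in $B'$, and $B=B'$ if $j\ge2$. Let $C_2$ act on both groups by $-1$.

By \eqref{eq:action}, $s_1(k)$ and $\varphi(s_1)$ are complexes of abelian groups on which $C_2$ acts by $-1$. A complex of abelian groups is quasi-isomorphic to the sum of its shifted homology groups, and every chain map commutes with $-1$. So there are equivariant maps $B[j]\to\varphi(s_1)$ and $s_1(k)\to B'[j]$ that induce the identity on $\pi_j$.

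By Cor.~\ref{cor:phi}(a), $\varphi(f_1)\to\varphi(s_1)$ is an equivariant equivalence on $0$-connected covers. The first of these maps therefore lifts equivariantly to $\varphi(f_1)$. We get equivariant maps
$$
B[j]\longrightarrow\varphi(f_1)\longrightarrow f_1(k)\longrightarrow s_1(k)\longrightarrow B'[j],
$$
whose composite induces the inclusion of $B$ in $B'$. Apply $\pi_{-1}(-)^\hC$. By \eqref{eq:vanish}, the map
$$
H^{j+1}(C_2,B)\longrightarrow H^{j+1}(C_2,B')
$$
is zero. For $j$ odd, this map is the inclusion of the $2$-torsion of $B$ in that of $B'$. For $j$ even, it is the identity of $B/2B$. In either case $B=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:K}]
Take $k=F$. The spectrum $\varphi(s_0)$ has homotopy only in negative degrees. So Prop.~\ref{prop:one} gives $\pi_j\varphi(f_0)=0$ for $j\ge1$, which is the first assertion. The group $\SK(D)$ is a $2$-group, so it is trivial before localization as well. Since $\pi_2s_1(F)=\pi_3s_1(F)=0$, we have
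$$
K_2(D)=\pi_2f_2(F)=H_2(z^2_D(F))\cong H_2(z^2(F))=K_2(F)
$$
by Prop.~\ref{prop:high}. By (K1) this isomorphism is the reduced norm. At odd primes the reduced norm on $K_2$ is always an isomorphism, as $\ind(D)$ is a power of $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:unitary}]
Let $a\in D^*$ represent an element of the group in question. Then $\Nrd(\tau(a))=\Nrd(a)$, so $\tau(a)=a$ in $K_1(D)$ by Th.~\ref{th:K}. We use the duality shifted by $n=1$, which acts on $K_1(D)$ by $b\mapsto\tau(b)$. By Lemma~\ref{lem:wall} it is enough to lift $a$ to $\pi_1\,f_1(k)^\hC$, where $k$ is the center of $D$.

(a) Here $k=K$. By Prop.~\ref{prop:one}, $\pi_1\,s_1(K)^\hC$ is the group of $\tau$-invariants of $K_1(D)$, and it contains $a$. The obstruction to lifting $a$ lies in $\pi_0\,f_2(K)^\hC$. We show that this group is zero. Let $\varepsilon$ be the rank one Galois lattice over $F$ given by the character of $K/F$.

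For $q\ge3$, the complex $s_q(K)\simeq z^q(K)$ agrees with its \'etale version. So \eqref{eq:action} and Galois descent give
$$
\pi_j\,s_q(K)^\hC=H^{2q-j}_{\et}\big(F,\Z(q)\otimes\varepsilon^{\otimes(q+1)}\big).
$$
The cohomology on the right vanishes in degrees greater than $\max(q,4)$, because it vanishes rationally above degree $q$ and $\cd_2F\le3$. In particular, these groups are zero for $j\le1$. Homotopy fixed points commute with the limit $f_3=\varprojlim f_3/f_q$. Hence $\pi_0\,f_3(K)^\hC=0$.

For $q=2$, take homotopy fixed points in the triangle
$$
z^2(K)\longrightarrow R\Gamma_{\et}(K,\Z(2))[4]\longrightarrow H^4_{\et}(K,\Z(2)).
$$
This gives
$$
\pi_0\,s_2(K)^\hC=\ker\big(H^4_{\et}(F,\Z(2)\otimes\varepsilon)\to H^4_{\et}(K,\Z(2))\big).
$$
By the exact sequence $0\to\varepsilon\to\Z[\mathrm{Gal}(K/F)]\to\Z\to0$, this kernel is a quotient of $H^3_{\et}(F,\Z(2))=0$. This proves (a).

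(b) Here $k=F$, $\tau$ is symplectic, and $\Nrd(a)=\lambda^2$ with $\lambda\in F^*$. Let $g(E)$ be the $0$-connected cover of $\GW^{[1]}(D_E,\tau)$. The map \eqref{eq:hl} induces a map $\HH(g)\to\HH(f_1)^\hC$.

By Morita theory, $\pi_jg(\bar F)=\pi_j\GW^{[3]}(\bar F)$ for $j\ge1$. The symplectic group is perfect, and alternating forms are classified by their rank. So \eqref{eq:bott} shows that $H$ is a Galois equivariant isomorphism from $K_1(D_{\bar F})=\bar F^*$ to $\pi_1g(\bar F)$. Its composite with the forgetful map is squaring.

By Karoubi's rigidity theorem \cite{Ka} (see also \cite{BKSO}), $\pi_j(\GW^{[3]}(\bar F);\Z/2)\cong\pi_{j+2}(KO;\Z/2)$ for $j\ge2$. This group is $\Z/2$ for $j=2$, which is accounted for by $-1\in\bar F^*$, and it is zero for $j=3,4,5$. So $\pi_jg(\bar F)$ is uniquely divisible for $j=2,3,4$. It follows that $H^j(F,\pi_jg(\bar F))=0$ for all $j\ge2$, and hence $\lambda$ lifts to $\pi_1\HH(g)$.

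Let $y\in\pi_1\HH(f_1)^\hC$ be the image of such a lift. By Cor.~\ref{cor:phi}(c), $y$ and $a$ have the same image in $\pi_1\HH(f_1)$, since both map to $\lambda^2$. The boundary of $y$ in $\pi_0\,\varphi(f_1)^\hC$ therefore maps to zero in $\pi_0\varphi(f_1)$. That map is injective, because $\varphi(f_1)$ has no homotopy in positive degrees by Prop.~\ref{prop:one}. So $y$ lifts to $\pi_1\,f_1(F)^\hC$. The image of this lift in $K_1(D)$ has reduced norm $\lambda^2$, so it equals $a$.
\end{proof}

\section{Proof of the theorem on Whitehead groups}

In this section $F$ has characteristic $0$ and $\cd_2F\le3$, and we no longer localize at $2$. For a connected reductive group $H$, let $RH(F)$ be the normal subgroup of points that are $R$-equivalent to $1$. We will use the norm principle of Gille and Merkurjev \cite{G1}, \cite{M1}: for every character $\rho$ of $H$ and every finite extension $E'/E$ of fields containing $F$,
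\begin{equation}\label{eq:np}
N_{E'/E}\big(\rho(RH(E'))\big)\subseteq\rho(RH(E)).
\end{equation}

For a proper variety $X$, let $A_0(X,K_1)$ be the cokernel of the tame symbol
$$
\textstyle\bigoplus_{\dim x=1}K_2(F(x))\longrightarrow\bigoplus_{\dim x=0}F(x)^*.
$$
It has a norm map to $F^*$. Grouping the points of $X$ by their images gives the following criterion.
\begin{equation}\label{eq:fib}
\text{\parbox{0.84\textwidth}{A proper map $X\to Y$ is bijective on $A_0(-,K_1)$ if $A_0(X_y,K_1)\to F(y)^*$ is bijective for all closed points $y$, and $K_2(F(y))$ is generated by norms from closed points of $X_y$ for all points $y$ of dimension $1$.}}
\end{equation}

\begin{lemma}\label{lem:norms}
Let $E$ be a field of characteristic $0$ with $\cd_2E\le n+2$, where $n\in\{1,2\}$.
\begin{enumerate}
\item[(a)] Let $\xi$ be an element of $I^3E$, or a $2$-primary element of $H^3(E,\Q/\Z(2))$. Then $K_n(E)$ is generated by norms from finite extensions over which $\xi$ vanishes.
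\item[(b)] Let $n=1$, and let $q$ be a form of dimension at least $3$ that is congruent modulo $I^3E$ to a form $q_0$ of smaller dimension. Then the quadric $X_q$ satisfies $A_0(X_q,K_1)\cong E^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be a $3$-fold Pfister form, and let $Z$ be the quadric of a $5$-dimensional neighbor of $\pi$. By \cite[Th.~2.1]{OVV}, the norms from closed points of $Z$ generate the kernel of multiplication by the symbol of $\pi$ from $K_n(E)/2$ to $K^M_{n+3}(E)/2=0$. They also include $2K_n(E)$, so they generate $K_n(E)$. Part (a) follows by transitivity of norms. For this, write $\xi\in I^3E$ as a sum of scalar multiples of $3$-fold Pfister forms. For $\xi\in H^3$, write its multiple of order $2$ as a sum of symbols, and use induction on the order.

For (b), write $q-q_0$ as a sum of $s$ scalar multiples of $3$-fold Pfister forms, and use induction on $s$. If $s=0$, then $q$ is isotropic and $X_q$ is rational, so the assertion holds. Otherwise let $Z$ be attached to the last of these forms. Over every finite extension of $E$, the norm map on $A_0(Z,K_1)$ is surjective by the above, and it is injective by Rost's theorem \cite{Ro} (see also \cite[\S4]{V}). By \eqref{eq:fib}, part (a) and the induction hypothesis, each of the maps
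$$
X_q\longleftarrow X_q\times Z\longrightarrow Z\longrightarrow\operatorname{Spec}E
$$
is bijective on $A_0(-,K_1)$.
\end{proof}

We will need central simple $F$-algebras with orthogonal involution $(A,\sigma)$ of the following two kinds.
\begin{enumerate}
\item[(I)] $A$ is split, and $\sigma$ is adjoint to a form of even dimension at least $6$ that is congruent modulo $I^3F$ to a form of smaller dimension.
\item[(II)] $A$ has degree $12$, $\sigma$ has trivial discriminant, and one component of the Clifford algebra of $\sigma$ is split.
\end{enumerate}
Call a finite extension $E/F$ \emph{good} if $\ind(A_E)\le2$ and $\sigma_E$ is isotropic in case (I), or hyperbolic in case (II).

\begin{lemma}\label{lem:good}
If $\lambda\in F^*$ and $\lambda^2\in\Nrd(A^*)$, then $\lambda$ is a product of norms from good extensions.
\end{lemma}

\begin{proof}
If $A$ is split, this is Lemma~\ref{lem:norms}(a). So we may assume that we are in case (II), with $A$ of index $2$ or $4$.

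Suppose that $\ind(A)=2$, and let $C$ be the corresponding conic. Over $F(C)$ the involution is adjoint to a form $q\in I^3$. The Arason invariant of $q$ is unramified on $C$, so it comes from a $2$-primary class $\xi\in H^3(F,\Q/\Z(2))$; see \cite{KRS}. If $\xi_E=0$, then $q_{E(C)}$ lies in $I^4$ and has dimension $12$, so it is hyperbolic. Then $\sigma_E$ is hyperbolic by \cite{PSS}. Now apply Lemma~\ref{lem:norms}(a) to $\xi$.

Suppose that $\ind(A)=4$. Then $\lambda$ is a spinor norm of an Albert form of $A$, by \cite[\S16]{KMRT}. So it is a product of norms from quadratic extensions over which this form is isotropic. Over these extensions $A$ has index $2$, and the previous case applies.
\end{proof}

The next proof adapts the method of Chernousov and Merkurjev \cite{CM2}, who computed $R$-equivalence on spinor groups of quadratic forms.

\begin{proposition}\label{prop:spin}
In cases {\rm(I)} and {\rm(II)}, the group $S=\Spin(A,\sigma)$ satisfies $S(F)=RS(F)$.
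\end{proposition}

\begin{proof}
Let $\Gamma$ be the Clifford group, a central extension of $\SO(A,\sigma)$ by $\Gm$. Let $\rho\colon\Gamma\to\Gm$ be the spinor norm. It has kernel $S$, and it is the squaring map on scalars.

Let $Y$ be the Severi--Brauer variety of $A$, and let $X$ be the product of $Y$ and the involution variety of $\sigma$. Thus $X(E)\ne\varnothing$ if and only if $A_E$ is split and $\sigma_E$ is isotropic. Over such a field $\rho$ is split by a cocharacter. The fibers of $X\to Y$ are quadrics to which Lemma~\ref{lem:norms} applies. So $A_0(X,K_1)\cong A_0(Y,K_1)$ by \eqref{eq:fib}, and the latter group is $K_1(A)$ by \cite{MS}. By Th.~\ref{th:K}, the norm identifies $A_0(X,K_1)$ with $\Nrd(A^*)$.

Let $O$ be the semilocal ring of the $t$-line at $\{0,1\}$. Consider $f\in O^*\cap\rho(\Gamma(F(t)))$ with $f(0)=1$. A generically trivial $S$-torsor over a regular semilocal $F$-domain is trivial \cite{FP}. So $f=\rho(g)$ for some $g\in\Gamma(O)$, and we can arrange that $g(0)=1$. The class
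$$
\Theta(f)=g(1)\in\Gamma(F)/RS(F)
$$
does not depend on the choice of $g$, and $\Theta$ is a homomorphism.

For a closed point $z$ of $X\times\Gm$ with second coordinate $u$, put $f_z=N_{F(z)/F}(1-t+tu)$, and extend this multiplicatively to zero-cycles. By \eqref{eq:np}, $\Theta(f_z)$ is defined. We claim that it depends only on the class of $z$ in the Suslin homology group $H_0(X\times\Gm)$.

To see this, let $Z\subset\A^1\times X\times\Gm$ be an integral curve that is finite and surjective over the $s$-line $\A^1$. Let $f(s,t)$ be the norm of $1-t+tu$ from $Z$ to $\A^1$. Then $f(i,t)=f_{Z(i)}$ for $i=0,1$. Also $f(s,0)=1$, and $f(s,1)$ is a unit of $F[s]$, hence a constant. By \eqref{eq:np} and \cite{FP}, $f=\rho(g)$ for a point $g$ of $\Gamma$ over the semilocal ring of the plane at $\{0,1\}^2$. The path $h(s)=g(s,1)g(s,0)^{-1}$ has constant spinor norm, so $h(1)h(0)^{-1}\in RS(F)$. Since $h(i)$ represents $\Theta(f_{Z(i)})$, the claim follows.

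By motivic duality, $H_0(X\times\Gm)=\mathrm{CH}_0(X)\oplus A_0(X,K_1)$. The first summand is represented by cycles on $X\times\{1\}$, for which $f_z=1$. We therefore get a homomorphism
$$
\beta\colon\Nrd(A^*)\to\Gamma(F)/RS(F)\qquad\text{with}\quad\beta(f_z(1))=\Theta(f_z).
$$
If $E$ is good, then $X_E$ has a zero-cycle of degree $2$. Together with $u\in E^*$, it gives a cycle $z$ with $f_z=N_{E/F}(1-t+tu)^2$. This is the spinor norm of a path of scalars, so $\beta(N_{E/F}(u)^2)=N_{E/F}(u)$. By Lemma~\ref{lem:good},
\begin{equation}\label{eq:beta}
\beta(\lambda^2)=\lambda\qquad\text{whenever }\lambda^2\in\Nrd(A^*).
\end{equation}

Since $S(F)$ is Zariski dense, it is generated by the rational points of any dense open subset. So it suffices to treat an $x\in S(F)$ whose image in $\SO(A,\sigma)$ is $(1-a)(1+a)^{-1}$, where $a$ is skew and invertible, with separable reduced characteristic polynomial.

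The Cayley path $(1-ta)(1+ta)^{-1}$ has spinor norm $\Nrd(1+ta)$ modulo squares. So it lifts to some $g\in\Gamma(O)$ with $\rho(g)=\Nrd(1+ta)$ and $g(0)=1$. Then $g(1)=\lambda x$ for a scalar $\lambda$ with $\lambda^2=\Nrd(1+a)$.

Write $F[a]=\prod E_i$ and $a=(a_i)$, with each $E_i$ a field. The field $E_i$ splits $A$, and the eigenline of $a$ for the nonzero eigenvalue $a_i$ is isotropic. Thus $X(E_i)\neq\varnothing$, and
$$
\textstyle\Nrd(1+ta)=\prod_iN_{E_i/F}\big(1-t+t(1+a_i)\big)
$$
has the form $f_z$. Hence $g(1)$ represents $\beta(\lambda^2)$, which equals $\lambda$ by \eqref{eq:beta}. So $x\in RS(F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:KT}]
For classical groups not of type $A$, the group $W(F,G)$ is trivial or isomorphic to some $\KS(D)$ \cite{MY}, so Th.~\ref{th:unitary}(b) applies. For exceptional groups, including the trialitarian ones, $W(F,G)$ is trivial over every field of characteristic $0$ unless the index is one of
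$$
{}^2E_{6,1}^{35},\qquad E_{7,1}^{48},\qquad E_{7,1}^{66},\qquad E_{8,1}^{91},\qquad E_{8,1}^{133}.
$$
This is the combined work of many authors; see \cite{G2}, completed by \cite{PTW}, \cite{ACP} and \cite{Th}. We treat the first four of these indices, using Bourbaki's numbering.

In each case a single simple root $\alpha$ is circled. Let $L$ be the centralizer of a maximal split torus, let $L'$ be its derived group, and let $\nu\colon L\to\Gm$ be the fundamental weight of $\alpha$. Then $\ker\nu=L'$. We have $G(F)=G(F)^+L(F)$ by \cite[\S6]{BT}, and $G(F)^+=RG(F)$ by \cite[Th.~7.2]{G2}. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
L'(F)=RL'(F)\qquad\text{and}\qquad\nu(L(F))=\nu(RL(F)).
\end{equation}

Let $E/F$ be finite, and suppose that all neighbors of $\alpha$ are circled in the index of $G_E$. Then the coroot $\alpha^\vee$ is defined over $E$ and splits $\nu$. So \eqref{eq:np} gives
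\begin{equation}\label{eq:circ}
N_{E/F}(E^*)\subseteq\nu(RL(F)).
\end{equation}
This applies in particular if $L'_E$ is quasi-split. To describe $L'$, we use the fact that the graded pieces of the unipotent radical are representations defined over $F$, so their Tits algebras are split.

\emph{Index $E_{8,1}^{91}$.} Here $L'=\Spin(q)$ with $\dim q=14$ and $q\in I^3F$. Prop.~\ref{prop:spin} gives the first part of \eqref{eq:goal}. By Lemma~\ref{lem:norms}(a) and \eqref{eq:circ}, $\nu(RL(F))=F^*$.

\emph{Index $E_{7,1}^{48}$.} Here $\alpha=\alpha_6$ and $L'=\Spin(q)\times\mathrm{SL}_1(Q)$, where $Q$ is a quaternion algebra and $q$ has dimension $10$, trivial discriminant and Clifford invariant $[Q]$. So $q$ is congruent modulo $I^3F$ to the norm form of $Q$, and Prop.~\ref{prop:spin} applies to it. The group $\mathrm{SL}_1(Q)$ is rational. This gives the first part of \eqref{eq:goal}.

The representation of $L$ with highest weight $\omega_7$ is a homomorphism $L\to\mathrm{GL}_1(Q)$, whose reduced norm is $2\omega_7-\alpha_7=\nu$. So every element of $\nu(L(F))$ is a norm from a splitting field of $Q$. Over such a field $q$ lies in $I^3$, and we conclude by Lemma~\ref{lem:norms}(a) and \eqref{eq:circ}.

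\emph{Index $E_{7,1}^{66}$.} Here $\alpha=\alpha_1$ and $L'=\Spin(A,\sigma)$ with $(A,\sigma)$ as in (II). The Clifford component belonging to the node $\alpha_3$ is split, and the other one is Brauer equivalent to $A$. Prop.~\ref{prop:spin} gives the first part of \eqref{eq:goal}.

The representation with highest weight $\omega_7$ is a homomorphism $L\to\mathrm{GL}_1(A)$ with reduced norm $\nu^6$. Since $\ind(A)$ divides $4$, every $\lambda\in\nu(L(F))$ satisfies $\lambda^2\in\Nrd(A^*)$. By Lemma~\ref{lem:good}, it remains to check \eqref{eq:circ} for good $E$. If $A_E$ is split, so is $L'_E$. Otherwise, as $\sigma_E$ is hyperbolic, one of the two half-spin nodes is circled over $E$. The Tits algebra of a circled node is split, so this node is $\alpha_3$, which is the only neighbor of $\alpha$.

\emph{Index ${}^2E_{6,1}^{35}$.} Here $L'=\mathrm{SU}(B,\tau)$, where $B$ has degree $6$ and the discriminant algebra is split. Then $B^{\otimes3}$ is split, so $\ind(B)$ divides $3$. By \cite{CM1}, $L'(F)/R$ is the unitary $\SK$ of $B$, which is trivial for square-free index \cite{Y}.

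The highest coroot is central in $L$ and has $\nu$-degree $2$, so $F^{*2}\subseteq\nu(RL(F))$. There is an extension $E/F$ of degree $1$ or $3$ such that $B\otimes_FE$ is split. Over $E$ the involution is adjoint to a hermitian form of trivial discriminant. Its trace form lies in $I^3E$, and $L'$ is quasi-split over any extension that makes this form hyperbolic. Lemma~\ref{lem:norms}(a) and \eqref{eq:circ} give $F^{*3}\subseteq\nu(RL(F))$. Hence $\nu(RL(F))=F^*$.
\end{proof}

\begin{corollary}
Let $F$ and $G$ be as in Th.~\ref{th:KT}. Then $G(F)$ is simple modulo its center. Moreover, $G(F)$ is dense in $\prod_{v\in V}G(F_v)$ for every finite set $V$ of inequivalent nontrivial absolute values of $F$.
\end{corollary}

\begin{proof}
The first assertion is Tits's simplicity theorem for $G(F)^+$. For the second, note that the absolute Galois group of $F_v$ embeds in that of $F$, so Th.~\ref{th:KT} applies over $F_v$. By \cite[\S6]{BT}, $G(F_v)$ is then generated by the $F_v$-points of the unipotent radicals of two opposite parabolic $F$-subgroups. These radicals are affine spaces over $F$, so they satisfy weak approximation.
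\end{proof}

\section{Examples}

\begin{example}
All three theorems apply to function fields of complex threefolds, to function fields of curves over $p$-adic fields or totally imaginary number fields, and to finite extensions of $\mathbb C((x,y,z))$. Ths.~\ref{th:unitary} and~\ref{th:K} also apply to function fields of surfaces over finite fields of odd characteristic. For $p$-adic curves, Th.~\ref{th:unitary}(a) contains the main theorem of \cite{Pe}, and it includes the case $p=2$ which is excluded there.
\end{example}

\begin{example}\label{ex:sharp}
The bound on the dimension in Th.~\ref{th:unitary}(a) is the best possible. Let $k_0=\Q(\sqrt{-1})$ and $k_1=k_0(\sqrt{11})$, and put $F=k_0(x_1,x_2)$ and $K=k_1(x_1,x_2)$. Then $\cd_2F=4$. The division algebra
$$
D=(2,x_1)_K\otimes_K(5,x_2)_K
$$
has exponent $2$ and a unitary $K/F$-involution $\tau$. Let $N_1=k_1(\sqrt2)$ and $N_2=k_1(\sqrt5)$. By \cite[Ex.~5.2]{WY},
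$$
\SK(D,\tau)\cong\Br(N_1N_2/k_1;k_0)\big/\big(\Br(N_1/k_1;k_0)+\Br(N_2/k_1;k_0)\big),
$$
where $\Br(N/k_1;k_0)$ is the group of classes that are split by $N$ and have trivial corestriction to $k_0$.

The denominator has exponent $2$. A place of $k_0$ above $5$ splits into two places of $k_1$, and $N_1N_2/k_1$ has local degree $4$ at each of them. The class with invariants $\frac14$ and $-\frac14$ at these two places, and $0$ elsewhere, lies in the numerator and has order $4$. So $\SK(D,\tau)\ne1$.
\end{example}

\end{document}
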